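\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{ConditionM}{Condition M}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathbb{E}_n}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\K}{\mathbf{K}}
\renewcommand{\P}{\mathrm{P}}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp Strong Approximation]{Intersection Bounds: Sharp Strong Approximation and Inference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a sum of independent, centered random vectors of norm at most $b$ can be coupled with a Gaussian vector so that the error in every direction is sub-exponential at scale $b$. The constant does not depend on the dimension, the covariance, or the number of summands. We apply this coupling to the theory of Chernozhukov, Lee, and Rosen (2013), whose strong approximation for an estimator with $K$ series terms requires $K^5/n\to0$. With bounded errors we obtain the rate $\sqrt{K/n}\log n$ for general bases and any fixed number of covariates, and we show that their confidence intervals for intersection bounds are valid when $K\log^3n/n\to0$. Neither the rate nor the growth condition can be improved. With $q$ moments, our growth condition is sharp up to logarithms. We also obtain the rate $(nh^d)^{-1/2}\log(1/h)$ for kernel estimators, and the rate $n^{-1/2}\log^{d+1}n$ for the empirical distribution function, in every dimension $d$.

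\medskip
\noindent\textsc{Key words.} Strong approximation, coupling, series and kernel estimators, intersection bounds, stochastic localization, exchangeable pairs.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines how accurately a series estimator can be approximated, as a process, by a Gaussian process. Our motivation is inference on an intersection bound
\[
\theta_{n0}=\inf_{v\in\V}\theta_n(v),
\]
where the bounding function $\theta_n$ is estimated nonparametrically. \citet{CLR}, henceforth CLR, show that their precision-corrected estimator gives valid confidence intervals for $\theta_{n0}$ if the studentized estimator of $\theta_n$ is uniformly close to a Gaussian process. Their Theorem 7 supplies this approximation for any asymptotically linear series estimator. It rests on Yurinskii's coupling, and with $K$ terms it requires $K^5/n\to0$, up to logarithms. Uniform consistency, by contrast, requires little more than $K/n\to0$.

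We close this gap by means of a new coupling. If $S$ is a sum of independent, centered vectors of norm at most $b$, we construct a Gaussian vector $G$ with the same covariance such that
\begin{equation}\label{eq:intro}
\sup_{|u|\le1}E\exp\left(\frac{|\langle u,S-G\rangle|}{Cb}\right)\le2,
\end{equation}
where $C$ is an absolute constant. From this inequality we derive
\begin{itemize}
\item[(i)] a strong approximation for general series estimators that contains Theorem 7 of CLR and has rate $\sqrt{K/n}\log n$ when the errors are bounded,
\item[(ii)] validity of the CLR procedure for conditional means when $Kn^{2/q}\log^3n/n\to0$, where $q\in(2,\infty]$ is the number of moments of the errors,
\item[(iii)] strong approximations for kernel estimators and empirical distribution functions in which the exponent of the effective sample size is $-1/2$ in every dimension.
\end{itemize}
We also prove lower bounds. For bounded errors, the rate in (i) and the condition in (ii) are sharp, including the powers of $\log n$.

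Our work builds on the literature on Gaussian couplings in the Euclidean norm. The results of \citet{Zhai}, \citet{EMZ}, \citet{Bonis}, and \citet{FSWW} reduce the growth condition to $K^2/n\to0$, and Zhai's lattice example shows that no Euclidean bound can go further. The closest result to \eqref{eq:intro} is that of \citet{Ruan}, who constructs a single coupling that controls the second moment of the error along each eigenvector of the covariance. To control a supremum we need all directions and exponential tails. Bounds for individual directions were obtained by \citet{FK} for log-concave summands. On the real line, exponential transport bounds are due to \citet{Rio09} and \citet{Zaitsev}, and \eqref{eq:intro} extends the bounded case to all dimensions.

A second group of papers works directly in the uniform norm. The version of Yurinskii's coupling in \citet{CMU25} leads to the condition $K^3/n\to0$, up to logarithms. The refinements in \citet{CMU26} match more moments, which in general requires a non-Gaussian target. Hungarian constructions give nearly optimal rates for partitioning estimators with one covariate \citep{CFF} and for Haar bases \citep{CY}. They rely on the local structure of the estimator, and for smooth kernels their rates deteriorate with the dimension \citep{Rio94,CY}. Finally, one can approximate the law of a supremum without coupling the process, as in \citet{CCK}, \citet{BCCK}, and \citet{CCKK}. That route gives coverage statements under growth conditions of the same polynomial order as in (ii), but it does not give (i) or (iii).

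\subsection*{Plan of the Paper}
Section \ref{sec:overview} introduces the examples and describes the argument. Section \ref{sec:general} states the coupling, Section \ref{sec:cases} applies it, and Section \ref{sec:sharp} gives the lower bounds. Section \ref{sec:conclusion} lists what remains open. All proofs are in the appendices.

\subsection*{Notation}
We write $|\cdot|$ for Euclidean, Hilbert space, and Hilbert--Schmidt norms, and $\|\cdot\|$ for the operator norm. A prime denotes transposition. We put $\|\xi\|_m=(E|\xi|^m)^{1/m}$ and $\|\xi\|_{\psi_1}=\inf\{c>0:Ee^{|\xi|/c}\le2\}$. The sample average is $\En$, and $\mathbb G_n=\sqrt n(\En-E)$. The relation $\lesssim$ hides a constant that does not depend on $n$. For a subset $\A$ of the unit ball of a Hilbert space, with covering numbers $N(\varepsilon,\A)$, let
\[
\Gamma(\A):=1+\int_0^1\log N(\varepsilon,\A)\,d\varepsilon .
\]
Distributions may depend on $n$, and probability spaces are enlarged when needed.

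\section{Examples and Informal Overview}\label{sec:overview}

\subsection*{Example A: Series Estimators}
After linearization, a studentized series estimator has the form $v\mapsto a_n(v)'S$. Here $a_n(v)$ is a unit vector in $\R^K$, and $S$ is a sum of $n$ independent vectors whose norms are of order $b=\sqrt{K/n}$. The Euclidean distance from $S$ to any Gaussian counterpart can be of order $b\sqrt K$. However, the vectors $a_n(v)$ lie on a low-dimensional surface, and polynomially many of them approximate all the others. By \eqref{eq:intro}, the largest error over that many directions is of order $b\log n$.

\subsection*{Example B: Kernel Estimators}
Fourier inversion expresses $\K((z-Z_i)/h)$ as an inner product of a vector that depends on $z$ and a vector that depends on $Z_i$. Their norms do not depend on $h$. A kernel estimator therefore has the same form as in Example A, with $b=(nh^d)^{-1/2}$. The covariance now has eigenvalues of many different orders, so it matters that \eqref{eq:intro} places no condition on them.

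\subsection*{Overview of the Argument}
We observe $S$ through Gaussian noise whose precision increases with time, and we build $G$ from the innovations of the observation process. This is the stochastic localization of \citet{Eldan}. With precision proportional to the identity, it gives the coupling used by \citet{Ruan}. The error $S-G$ is an integral of conditional expectations, which we estimate with exchangeable pairs. As in \citet{Bonis}, the symmetry of the pair cancels the third-order term.

Three further steps lead to \eqref{eq:intro}. First, we reveal an eigendirection with large eigenvalue $\lambda$ at a speed proportional to $\lambda^{-1/3}$. This keeps the fourth-order term under control for every spectrum. Second, we weight each exchange by the acceptance probability of \citet{Barker}, which is bounded, and so all moments can be estimated. Third, we combine the contributions of different times by an entropy argument. \citet{FSWW} use martingale orthogonality at this point to avoid a logarithmic loss. Entropy serves the same purpose and also gives the correct tail.

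\section{Strong Approximation under General Conditions}\label{sec:general}

Let $X_1,\dots,X_n$ be independent, centered, square integrable random vectors in a real separable Hilbert space, and let $S=\sum_iX_i$. A \emph{Gaussian counterpart} of $S$ is a centered Gaussian vector on the same probability space with the same covariance. Our main result is the following.

\begin{theorem}[\textbf{Dimension-Free Coupling}]\label{thm:main}
Suppose that $|X_i|\le b$ a.s.\ for each $i$. Then $S$ has a Gaussian counterpart $G$ such that
\[
\|\langle u,S-G\rangle\|_{\psi_1}\le Cb|u|\quad\text{for all }u,
\]
where $C$ is an absolute constant.
\end{theorem}

\begin{remark}
In $\R^K$, Theorem \ref{thm:main} and Minkowski's inequality give $\|S-G\|_{\psi_1}\lesssim b\sqrt K$. This strengthens the optimal $L^2$ bound of \citet[Corollary 2.1]{FSWW} to an exponential one, apart from the value of the constant. The exponential tail in Theorem \ref{thm:main} cannot be replaced by $\exp(-x^\alpha)$ with $\alpha>1$, since a union bound would then contradict Part 1 of Theorem \ref{thm:sharp}.
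\end{remark}

For $2\le q<\infty$ let $\Delta_q=(\sum_iE|X_i|^q)^{1/q}$, and let $\Delta_\infty=\max_i\operatorname{ess\,sup}|X_i|$.

\begin{corollary}[\textbf{Coupling of Processes}]\label{cor:process}
For each $q\in[2,\infty]$ and each subset $\A$ of the unit ball with $\Gamma(\A)<\infty$, there is a Gaussian counterpart $G$ of $S$ such that
\[
E\sup_{a\in\A}|\langle a,S-G\rangle|\le C\,\Delta_q\,\Gamma(\A)^{1-2/q},
\]
where $C$ is an absolute constant.
\end{corollary}

\section{Strong Approximation and Inference in Leading Cases}\label{sec:cases}

\subsection{Asymptotically Linear Series Estimators}
Let $\widehat\theta_n(v)=p_n(v)'\widehat\beta_n$, where $p_n(v)\ne0$ is a vector of $K=K_n$ series terms. Given a positive definite matrix $\Omega_n$, define
\[
\sigma_n(v)=\frac{|\Omega_n^{1/2}p_n(v)|}{\sqrt n},\qquad
a_n(v)=\frac{\Omega_n^{1/2}p_n(v)}{|\Omega_n^{1/2}p_n(v)|},\qquad
t_n(v)=\frac{\widehat\theta_n(v)-\theta_n(v)}{\sigma_n(v)} .
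\]

\begin{theorem}[\textbf{Strong Approximation for Series Estimators}]\label{thm:series}
Suppose that
\[
t_n(v)=a_n(v)'n^{-1/2}\sum_{i=1}^nu_{i,n}+R_n(v),\qquad v\in\V,
\]
where the $u_{i,n}$ are independent and centered, with $n^{-1}\sum_iEu_{i,n}u_{i,n}'=I_K$. Fix $q\in[2,\infty]$. Suppose that $n^{-1}\sum_iE|u_{i,n}|^q\le\zeta_n^q$, or that $|u_{i,n}|\le\zeta_n$ if $q=\infty$. Let $\Gamma_n=\Gamma(a_n(\V))$. Then there is $\N_n\sim N(0,I_K)$ such that
\[
\sup_{v\in\V}|t_n(v)-a_n(v)'\N_n|\le\sup_{v\in\V}|R_n(v)|+O_\P\big(\zeta_nn^{1/q-1/2}\,\Gamma_n^{1-2/q}\big).
\]
\end{theorem}

\begin{remark}[Comparison with CLR]
One always has $\Gamma_n\lesssim K$. Inserting this bound with $q=3$ gives the process approximation in Theorem 7 of CLR. Their inference theory also assumes, in Condition NS.1(b), a Lipschitz bound that is polynomial in $n$ on a bounded subset of $\R^d$. This gives $\Gamma_n\lesssim\log n$. If $\zeta_n\lesssim\sqrt K$, as for splines and trigonometric series, our coupling error is then of order
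\[
\left(\frac{K^{q/(q-2)}\log^2n}{n}\right)^{1/2-1/q}\quad(2<q<\infty),\qquad\quad\sqrt{\frac Kn}\,\log n\quad(q=\infty).
\]
For $q=3$ and $q=4$, the implied growth conditions also follow from the couplings cited in the introduction. The gain over those couplings occurs for $q>4$, where $K$ may exceed $\sqrt n$.
\end{remark}

\subsection{Inference on Intersection Bounds}
Let $(Y_i,V_i)$ be i.i.d., let $\theta_n(v)=E[Y_i|V_i=v]$, and put $\epsilon_i=Y_i-\theta_n(V_i)$ and $p_i=p_n(V_i)$. Let $\widehat\beta_n$ be the least squares estimator, with residuals $\widehat\epsilon_i$. Define $Q_n=Ep_ip_i'$, $\widehat Q_n=\En p_ip_i'$, and
\[
\Omega_n=Q_n^{-1}E[\epsilon_i^2p_ip_i']Q_n^{-1},\qquad
\widehat\Omega_n=\widehat Q_n^{-1}\En[\widehat\epsilon_i^{\,2}p_ip_i']\widehat Q_n^{-1}.
\]
Let $s_n$ and $\widehat a_n$ be defined as $\sigma_n$ and $a_n$, with $\widehat\Omega_n$ in place of $\Omega_n$.

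We recall the simulation-based procedure of CLR. Draw $\N\sim N(0,I_K)$ independently of the data, and let $k_{\mathsf V}(\gamma)$ be the conditional $\gamma$-quantile of $\sup_{v\in\mathsf V}\widehat a_n(v)'\N$. With $\bar k=k_\V(1-0.1/\log n)$, set
\begin{align*}
\widehat V_n&=\Big\{v\in\V:\widehat\theta_n(v)\le\inf_{\V}(\widehat\theta_n+\bar ks_n)+2\bar ks_n(v)\Big\},\\
\widehat\theta_{n0}(p)&=\inf_{v\in\V}\big[\widehat\theta_n(v)+k_{\widehat V_n}(p)s_n(v)\big].
\end{align*}

\begin{ConditionM}
Let $\mathcal S$ be the support of $V_i$. The following hold uniformly in $n$.
(i) $E[\epsilon_i^2|V_i]$ is bounded away from zero. For a fixed $q\in(2,\infty]$, $E[|\epsilon_i|^q|V_i]$ is bounded, where $q=\infty$ means that $|\epsilon_i|$ is bounded.
(ii) The eigenvalues of $Q_n$ are bounded above and away from zero, $0<|p_n(v)|\le\zeta_n$ on $\mathcal S$, and $\Gamma(a_n(\mathcal S))\lesssim\log n$.
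(iii) The set $\V\subseteq\mathcal S$ is nonempty, compact, and contained in a fixed bounded subset of $\R^d$, and $\theta_n$ and $p_n$ are continuous on $\V$.
(iv) With $\bar\theta_n(v)=p_n(v)'\widehat Q_n^{-1}\En[p_i\theta_n(V_i)]$, the standardized bias $B_n=\sup_{\mathcal S}|\bar\theta_n-\theta_n|/\sigma_n$ is $o_\P(1/\sqrt{\log n})$.
\end{ConditionM}

\begin{theorem}[\textbf{Estimation and Inference with Many Series Terms}]\label{thm:inference}
Suppose that Condition M holds and that
\begin{equation}\label{eq:growth}
\zeta_n^2\,n^{2/q}\log^3n\,/\,n\to0 .
\end{equation}
Then the following hold for each fixed $p\in[1/2,1)$.
\begin{enumerate}
\item[1.] There is $\N_n\sim N(0,I_K)$ with $\sup_{\mathcal S}|t_n-a_n'\N_n|\le B_n+O_\P(\zeta_nn^{1/q-1/2}\log n)$.
\item[2.] $\P\{\theta_{n0}\le\widehat\theta_{n0}(p)\}\ge p-o(1)$.
\item[3.] $|\widehat\theta_{n0}(p)-\theta_{n0}|=O_\P(\zeta_n\sqrt{\log n/n})$.
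\end{enumerate}
\end{theorem}

\begin{remark}[Smoothness]
Suppose that $1\lesssim|p_n(v)|\lesssim\sqrt K$ on $\mathcal S$, and that some $p_n'\beta$ approximates $\theta_n$ uniformly with error $O(K^{-s})$. Then M(iv) holds if $\sqrt{n\log n}\,K^{-s}\to0$. Example 5 of CLR combines a bias condition of this kind with $q=4$ and $K^5/n\to0$, and so needs $s>5/2$. Theorem \ref{thm:inference} needs $s>1$ when $q=4$, and $s>1/2$ when the outcome is bounded. The outcome is bounded in Examples A and B of CLR.
\end{remark}

\subsection{Kernel-Type Estimators}
Let $(U_i,Z_i)$ be i.i.d.\ in $\R^J\times\R^d$, with $J$ and $d$ fixed. The linear term of a kernel-type estimator is $\mathbb G_n(g_v)$, where
\[
g_v(U,Z)=\frac{e_j'U}{h^{d/2}f_n(z)}\K\Big(\frac{z-Z}{h}\Big),\qquad v=(z,j)\in\mathcal Z\times\{1,\dots,J\}.
\]
We assume that, for some $\eta\in(0,1]$,
\begin{equation}\label{eq:fourier}
\K(y)=\int e^{\mathrm i\omega'y}\widehat\K(\omega)\,d\omega,\qquad\int(1+|\omega|)^\eta|\widehat\K(\omega)|\,d\omega<\infty .
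\end{equation}
By the Plancherel and Cauchy--Schwarz inequalities, this holds with any $\eta<1/2$ for products of compactly supported Lipschitz functions of one variable. It therefore holds for finite sums of such products, which include the corresponding local polynomial equivalent kernels.

\begin{theorem}[\textbf{Strong Approximation for Kernel-Type Estimators}]\label{thm:kernel}
Assume \eqref{eq:fourier}. Let $\mathcal Z$ be a fixed bounded set on which $f_n\gtrsim1$, and let $h\le1/2$. Suppose that $\|U_i\|_q\lesssim1$ for some $q\in[2,\infty]$. Then there is a centered Gaussian process $\mathbb B_n(g_v)$, with the covariance of $\mathbb G_n(g_v)$, such that
\[
E\sup_v|\mathbb G_n(g_v)-\mathbb B_n(g_v)|\lesssim\frac{n^{1/q}\{\log(1/h)\}^{1-2/q}}{\sqrt{nh^d}} .
\]
Its paths are continuous if $f_n$ is continuous.
\end{theorem}

For bounded $U_i$ the rate is $(nh^d)^{-1/2}\log(1/h)$. Theorem 8 of CLR requires their Condition R on the law of $(U_i,Z_i)$, and $nh^{d+d_1}\to\infty$, where $d_1\ge1$ is the dimension of the errors. Apart from logarithms, the rates of \citet{CY} are $(nh^d)^{-1/(d\vee2)}$ for densities and $(nh^d)^{-1/(d+2)}$ for regression.

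\subsection{Empirical Distribution Functions}
The coupling also applies to discontinuous functions, such as indicators of boxes.

\begin{corollary}[\textbf{Multivariate Empirical Process}]\label{cor:edf}
Let $F_n$ be the empirical distribution function of $n\ge2$ i.i.d.\ observations from any distribution function $F$ on $\R^d$. There is an $F$-Brownian bridge $\mathbb B$ such that
\[
E\sup_{z\in\R^d}\big|\sqrt n\{F_n(z)-F(z)\}-\mathbb B(z)\big|\le C_d\,n^{-1/2}\log^{d+1}n,
\]
where $C_d$ depends only on $d$.
\end{corollary}

Smaller powers of $\log n$ are known for $d=1$ \citep{KMT} and for the uniform law with $d=2$ \citep{Tusnady}. For $d\ge3$, the earlier bounds known to us are of order $n^{-c}$ with $c<1/2$; see \citet{Rio94} and the discussion in \citet{CY}.

\section{Sharpness of the Rates and Growth Conditions}\label{sec:sharp}

All of our lower bounds come from a saturated model. Let $V_i$ be uniform on $\V=\{1/K,2/K,\dots,1\}$, where $K\le n$, and let $p_n(j/K)=\sqrt Ke_j$. Let $Y_i=\epsilon_i$ be independent of $V_i$, with mean zero and variance one. Then $\theta_n=0$, $Q_n=\Omega_n=I_K$, and $\zeta_n=\sqrt K$. Condition M holds whenever $\|\epsilon_i\|_q\lesssim1$. The linear term in Theorem \ref{thm:series} is
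\[
S_j=\sqrt{K/n}\sum_i\epsilon_i1\{V_i=j/K\},\qquad j=1,\dots,K.
\]

\begin{theorem}[\textbf{Lower Bounds}]\label{thm:sharp}
In this model, let $\N_n\sim N(0,I_K)$ be coupled with the data in any way.
\begin{enumerate}
\item[1.] Let $\epsilon_i$ have a fixed bounded law with $E\epsilon_i^3>0$. Suppose that $K\log n/n\to0$ and that $K\ge n^{1/2+c}$ for some $c>0$. Then, for some $c'>0$,
\[
\P\Big\{\max_j|S_j-\N_{nj}|\ge c'\sqrt{K/n}\,\log n\Big\}\to1 .
\]
\item[2.] Let $2<q<\infty$, and suppose that $Kn^{2/q}/(n\log n)\to\infty$. There are error laws with $E|\epsilon_i|^q\le2$ for which $\max_j|S_j-\N_{nj}|$ is not $O_\P(1)$.
\item[3.] Let $\epsilon_i$ have a fixed two-point law with $\kappa=E\epsilon_i^3>0$. Suppose that $K\log^3n/n\to c\in(0,\infty)$. Then, for $p\in[1/2,1)$,
\[
\limsup_{n\to\infty}\P\{\theta_{n0}\le\widehat\theta_{n0}(p)\}\le p^{\exp(\kappa\sqrt{8c}/3)}<p .
\]
\end{enumerate}
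\end{theorem}

Part 3 shows that \eqref{eq:growth} reflects a limit of the procedure itself. With a skewed binary outcome, the intervals undercover when the number of observations per cell is of order $\log^3n$.

\section{Conclusion}\label{sec:conclusion}

With bounded errors, general series estimators admit a strong approximation at the rate $\sqrt{K/n}\log n$, and the CLR intervals are valid when $K\log^3n/n\to0$. Both statements are sharp. We have not determined the best logarithmic factors for unbounded errors, which we handle by truncation, or the best power of $\log n$ in Corollary \ref{cor:edf}.

\appendix

\section{Proofs for Section \ref{sec:general}}

In this appendix $C$ denotes an absolute constant that may change from line to line.

\subsection{Tools and Auxiliary Results}
We use two standard moment inequalities, valid for $m\ge2$. If $\xi_i$ are independent centered Euclidean vectors with $|\xi_i|\le\beta$, then \citep[Theorem 4.1]{Pinelis}
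\begin{equation}\label{eq:bern}
\Big\|\sum_i\xi_i\Big\|_m\le C\sqrt m\Big(\sum_iE|\xi_i|^2\Big)^{1/2}+Cm\beta .
\end{equation}
If $\xi$ is standard normal and $g$ is a $C^1$ map between Euclidean spaces with bounded derivative, then the Maurey--Pisier inequality \citep[Theorem 2.2]{Pisier} gives
\begin{equation}\label{eq:poinc}
\|g(\xi)-Eg(\xi)\|_m\le C\sqrt m\,\|\nabla g(\xi)\|_m .
\end{equation}

\begin{lemma}[\textbf{Third Moments}]\label{lem:third}
Let $\mu$ be a finite measure on the unit ball of $\R^K$ such that $\Sigma=\int xx'\,d\mu$ is invertible. Then $\int|v'x|^3d\mu(x)\le|\Sigma^{1/3}v|^3$ for all $v$.
\end{lemma}

\begin{proof}
For $0\le\operatorname{Re}z\le1$, consider the operator that maps $v\in\mathbb C^K$ to the function $x\mapsto x'\Sigma^{-z/2}v$. Imaginary powers of $\Sigma$ are unitary. The operator is therefore a contraction into $L^\infty(\mu)$ when $\operatorname{Re}z=0$, and into $L^2(\mu)$ when $\operatorname{Re}z=1$. The family is bounded and analytic in $z$. By the interpolation theorem of \citet{Stein}, it is a contraction into $L^3(\mu)$ at $z=2/3$.
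\end{proof}

\subsection{Construction of the Coupling}\label{sec:construction}
Until the last step of the proof we work in $\R^K$. By scaling we take $b=1/2$. By restricting to the range of $\Sigma=ESS'$, we take $\Sigma$ to be invertible. Define
\[
\tau_t(\lambda)=\min\{1,\ t^3,\ t^2\lambda^{-1/3}\},\qquad T_t=\tau_t(\Sigma),
\]
and fix $t_*$ with $T_{t_*}=I$. A dot denotes the derivative in $t$, and integrals in $t$ run over $(0,t_*)$ unless stated otherwise. We have
\begin{equation}\label{eq:T}
\|T_t\|\le1\wedge t^3,\qquad\|\Sigma^{1/3}T_t\|\le t^2 .
\end{equation}
For each $\lambda$, apart from finitely many $t$,
\begin{equation}\label{eq:tau}
2\tau_t\le t\dot\tau_t\le3\tau_t\ \text{ if }\tau_t<1,\qquad\dot\tau_t=0\ \text{ if }\tau_t=1 .
\end{equation}

Let $(\widetilde X_i)$ be an independent copy of $(X_i)$. Put $\X=(X_i,\widetilde X_i)_{i\le n}$ and $D_i=\widetilde X_i-X_i$, so that $|D_i|\le1$. Let $W$ be a standard Brownian motion in $\R^K$ and let $\xi\sim N(0,I)$, with $\X$, $W$, and $\xi$ independent. Set
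\[
Z_t=\int_0^t\dot T_r^{1/2}dW_r,\quad Y_t=T_tS+Z_t,\quad\F_t=\sigma(Y_r:r\le t),\quad M_t=E[S|\F_t],
\]
and
\[
N_t=E[S-\Sigma Z_t|\F_t]=(I+\Sigma T_t)M_t-\Sigma Y_t .
\]

The innovation process $\bar Z_t=Y_t-\int_0^t\dot T_rM_r\,dr$ is a continuous $\F_t$-martingale with deterministic quadratic variation $T_t$. It is Gaussian by L\'evy's theorem. Let $\Pi_t=\Sigma(I+\Sigma T_t)^{-1}$ and $\Pi=\Pi_{t_*}$. All these matrices commute, and $\dot\Pi_t=-\Pi_t^2\dot T_t$. Hence
\[
G:=\int\Pi_t\,d\bar Z_t+\Pi^{1/2}\xi
\]
is centered Gaussian with covariance $(\Pi_0-\Pi)+\Pi=\Sigma$. Integration by parts gives
\[
\int\Pi_t\,d\bar Z_t=\Pi Y_{t_*}-\int\Pi_t\dot T_t(M_t-\Pi_tY_t)\,dt .
\]
Since $M_t-\Pi_tY_t=(I+\Sigma T_t)^{-1}N_t$ and $Y_{t_*}=S+Z_{t_*}$, we obtain
\begin{equation}\label{eq:error}
S-G=\int\Sigma\dot T_t(I+\Sigma T_t)^{-2}N_t\,dt+(I+\Sigma)^{-1}S-\Pi Z_{t_*}-\Pi^{1/2}\xi .
\end{equation}

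\subsection{Two Lemmas on the Observation Process}
The first lemma represents $w'N_t$ as the conditional expectation of a function with a small gradient. Gradients are taken in the variable $z$.

\begin{lemma}[\textbf{Representation by Exchangeable Pairs}]\label{lem:pair}
For $t\in(0,t_*]$ and $w\in\R^K$ there is a function $f(\X,z)$, smooth in $z$ with bounded gradient, such that
\[
E[f(\X,Z_t)|\X]=0,\qquad E[f(\X,Z_t)|\F_t]=w'N_t,
\]
and, for all $m\ge2$ and $0<r\le t$,
\begin{equation}\label{eq:grad}
\|T_r^{1/2}\nabla f(\X,Z_t)\|_m\le Cr^{3/2}\big(\sqrt m\,|\Sigma^{1/2}w|+m|w|\big)+Cm\,rt^2|\Sigma^{1/2}w| .
\end{equation}
\end{lemma}

\begin{proof}
Step 1. (Weights.) Let $\Lambda(x)=e^x/(1+e^x)$. For $s\in[0,1]$ and $\gamma\sim N(0,s)$, define
\[
\varphi_s(y)=\frac{\Lambda(y-s/2)}{E\Lambda(\gamma-s/2)} .
\]
The denominator is bounded away from zero, so the derivatives $\varphi_s^{(k)}$, $0\le k\le3$, are bounded by $C$. We claim that
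\begin{equation}\label{eq:weights}
E\varphi_s(\gamma)=1,\qquad E\varphi_s^{(1)}(\gamma)=1/2 .
\end{equation}
Only the second identity needs proof, and only for $s>0$. The density $g$ of $\gamma-s/2$ satisfies $g(-x)=e^xg(x)$, so $\Lambda g$ is even. Since $\Lambda^{(1)}(x)=\Lambda(x)\Lambda(-x)$ and $\Lambda(x)+\Lambda(-x)=1$, it follows that $\int\Lambda^{(1)}g=\frac12\int\Lambda g$, as claimed.

Write $s(x)=x'T_tx$, and define
\[
f(\X,z)=\sum_iw'D_i\{\varphi_{s(D_i)}(D_i'z)-1\}-w'\Sigma z .
\]
Given $\X$, we have $D_i'Z_t\sim N(0,s(D_i))$. Thus $E[f(\X,Z_t)|\X]=0$ by \eqref{eq:weights}.

Step 2. (Conditional expectation.) By the Cameron--Martin and Bayes formulas, the conditional law of $\X$ given $\F_t$ has density proportional to $\pi(S)=\exp(S'Y_t-S'T_tS/2)$ with respect to the law of $\X$. Exchanging $X_i$ and $\widetilde X_i$ preserves the law of $\X$ and the value of $s(D_i)$. It changes the sign of $D_i$ and interchanges $S$ and $S+D_i$. Moreover,
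\[
\pi(S)\,\Lambda\big(D_i'Z_t-s(D_i)/2\big)=\frac{\pi(S)\pi(S+D_i)}{\pi(S)+\pi(S+D_i)},
\]
and the right side is invariant under the exchange when $Y_t$ is held fixed. Therefore $E[D_i\varphi_{s(D_i)}(D_i'Z_t)|\F_t]=0$. Also $E[\widetilde X_i|\F_t]=0$, so that $-\sum_iE[D_i|\F_t]=M_t$. Together these give $E[f(\X,Z_t)|\F_t]=w'N_t$.

Step 3. (Fluctuation of the gradient.) We have
\[
T_r^{1/2}\nabla f(\X,z)=\sum_i(w'D_i)\,\varphi^{(1)}_{s(D_i)}(D_i'z)\,T_r^{1/2}D_i-T_r^{1/2}\Sigma w .
\]
For fixed $z$ the summands are independent. By \eqref{eq:T} their norms are at most $Cr^{3/2}|w'D_i|$, and $\sum_iE(w'D_i)^2=2|\Sigma^{1/2}w|^2$. Apply \eqref{eq:bern} conditionally on $Z_t$. The difference between $T_r^{1/2}\nabla f(\X,Z_t)$ and its conditional mean given $Z_t$ is then bounded in $L^m$ by the first term of \eqref{eq:grad}.

Step 4. (Mean of the gradient.) Let $\mu$ be one half of the sum of the laws of the $D_i$. This is a symmetric measure on the unit ball with $\int xx'd\mu=\Sigma$. The conditional mean in Step 3 has the law of $\Psi(\xi)$, where
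\[
\Psi(z)=\int(w'x)\big\{2\varphi^{(1)}_{s(x)}(x'T_t^{1/2}z)-1\big\}\,T_r^{1/2}x\,d\mu(x).
\]
By \eqref{eq:weights}, $E\Psi(\xi)=0$. Since $\mu$ is symmetric, $\Psi$ is even, and so $E\nabla\Psi(\xi)=0$. Two applications of \eqref{eq:poinc} give $\|\Psi(\xi)\|_m\le Cm\sup_z|\nabla^2\Psi(z)|$. Expanding the squared Hilbert--Schmidt norm and using the bound on $\varphi_s^{(3)}$, we get
\begin{align*}
|\nabla^2\Psi(z)|^2&\le C\iint|w'x|\,|w'y|\,|x'T_ry|\,(x'T_ty)^2\,d\mu(y)\,d\mu(x)\\
&\le C\int(w'x)^2\int|x'T_ry|\,(x'T_ty)^2\,d\mu(y)\,d\mu(x).
\end{align*}
The second line uses $2|w'x||w'y|\le(w'x)^2+(w'y)^2$ and the symmetry in $x$ and $y$. By H\"older's inequality, Lemma \ref{lem:third}, and \eqref{eq:T}, the inner integral is at most
\[
|\Sigma^{1/3}T_rx|\,|\Sigma^{1/3}T_tx|^2\le r^2t^4 .
\]
Hence $|\nabla^2\Psi|\le Crt^2|\Sigma^{1/2}w|$, which gives the second term of \eqref{eq:grad}.
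\end{proof}

The second lemma shows that the contributions of different times add in squares.

\begin{lemma}[\textbf{Integration over Scales}]\label{lem:entropy}
Let $F_t=f_t(\X,Z_t)$, where $f$ is jointly measurable and each $f_t$ is $C^1$ in $z$ with bounded gradient. Suppose that $E[F_t|\X]=0$ and $\int E|F_t|\,dt/t<\infty$. Suppose also that, for some $m\ge2$ and some measurable function $t\mapsto A_t$,
\[
\|T_r^{1/2}\nabla f_t(\X,Z_t)\|_m\le(r/t)A_t,\qquad0<r\le t\le t_* .
\]
Then $\Xi=\int E[F_t|\F_t]\,dt/t$ satisfies
\[
\P\Big\{|\Xi|>C\sqrt m\Big(\int A_t^2\,\frac{dt}t\Big)^{1/2}\Big\}\le2e^{-m}.
\]
\end{lemma}

\begin{proof}
Step 1. (Change of measure.) Let $B$ be any event with $\P(B)\ge e^{-m}$. Put
\[
L=\tfrac12\{1+1_B/\P(B)\},\qquad L_t=E[L|\F_t],\qquad H(t)=E[L_t\log L_t].
\]
Then $1/2\le L\le e^m$ and $EL=1$. The function $H$ is nondecreasing, with values in $[0,m]$. Since $E\Xi=0$,
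\begin{equation}\label{eq:tilt}
E[\Xi|B]=2E[L\Xi]=2\int E[L_tF_t]\,\frac{dt}t .
\end{equation}

Step 2. (A single time.) Fix $t$, and let $\mathcal G_r=\sigma(\X,W_s:s\le r)\supseteq\F_r$. For $r\le t$, martingale representation gives
\[
\bar L_r:=E[L_t|\mathcal G_r]=\bar L_0+\int_0^r\eta_s'\,dW_s .
\]
Put $\iota(r)=E[|\eta_r|^2/\bar L_r]$. For $s\le t$, It\^o's formula yields
\begin{equation}\label{eq:local}
\frac12\int_s^t\iota(r)\,dr=E[\bar L_t\log\bar L_t]-E[\bar L_s\log\bar L_s]\le H(t)-H(s).
\end{equation}
The inequality follows from $\bar L_t=L_t$, from $E[\bar L_s|\F_s]=L_s$, and from Jensen's inequality. The equality is the usual relation between entropy and drift; see \citet{Lehec}.

Write $\nabla f_t$ for $\nabla f_t(\X,Z_t)$. Since $E[F_t|\X]=0$, the Clark--Ocone formula reads $F_t=\int_0^tE[\nabla f_t|\mathcal G_r]'\dot T_r^{1/2}dW_r$. Therefore
\[
E[L_tF_t]=\int_0^tE[\eta_r'\dot T_r^{1/2}\nabla f_t]\,dr
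\le\int_0^t\iota(r)^{1/2}\big(E[\bar L_r|\dot T_r^{1/2}\nabla f_t|^2]\big)^{1/2}dr .
\]
The variable $\bar L_r$ is a probability density bounded by $e^m$, and $\dot T_r\le3T_r/r$ by \eqref{eq:tau}. Thus the last factor is at most
\[
\big(E[\bar L_r|\dot T_r^{1/2}\nabla f_t|^m]\big)^{1/m}\le e\,\|\dot T_r^{1/2}\nabla f_t\|_m\le CA_t\sqrt r/t .
\]
We now use the Cauchy--Schwarz inequality, the identity $r/t=\int_0^11\{\alpha t<r\}\,d\alpha$, and \eqref{eq:local}. They give
\[
E[L_tF_t]\le CA_t\Big(\int_0^t\iota(r)\frac rt\,dr\Big)^{1/2}\le CA_t\Big(\int_0^1\{H(t)-H(\alpha t)\}\,d\alpha\Big)^{1/2}.
\]

Step 3. (All times.) Since $0\le H\le m$, for every $\varepsilon>0$ we have
\[
\int_\varepsilon^{t_*}\{H(t)-H(\alpha t)\}\frac{dt}t\le\int_{\alpha t_*}^{t_*}H(t)\frac{dt}t\le m\log(1/\alpha).
\]
Also $\int_0^1\log(1/\alpha)\,d\alpha=1$. Hence \eqref{eq:tilt}, Step 2, and the Cauchy--Schwarz inequality give $E[\Xi|B]\le x:=C\sqrt m(\int A_t^2\,dt/t)^{1/2}$. If $\{\Xi>x\}$ had probability at least $e^{-m}$, taking it as $B$ would give a contradiction. The same argument applies to $-\Xi$.
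\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $|u|\le1$ and $m\ge2$. The vector $G$ of Section \ref{sec:construction} depends on neither. In finite dimension it therefore suffices to prove
\begin{equation}\label{eq:goal}
\P\{|u'(S-G)|>Cm\}\le Ce^{-m}.
\end{equation}
We split $u'(S-G)$ into a fixed number of terms and prove such a bound for each. By Markov's inequality, an $L^m$ norm of at most $Cm$ is enough.

Step 1. (Small eigenvalues and boundary terms.) By \eqref{eq:bern},
\begin{equation}\label{eq:Smom}
\|w'S\|_m\le C\sqrt m\,|\Sigma^{1/2}w|+Cm|w|,
\end{equation}
and the same bound holds for $G$. So the component of $u$ in the eigenspaces of $\Sigma$ with $\lambda<m$ contributes at most $Cm$ in $L^m$. From now on we assume that $u$ lies in the span of the eigenspaces with $\lambda\ge m$. Every $w$ in this span satisfies
\begin{equation}\label{eq:large}
m|w|\le\sqrt m\,|\Sigma^{1/2}w| .
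\end{equation}
The last three terms of \eqref{eq:error} contribute at most $Cm$ in $L^m$, by \eqref{eq:Smom} and $\|\Pi\|\le1$. It remains to bound $\int w_t'N_t\,dt/t$, where
\[
w_t=\omega_t(\Sigma)u,\qquad\omega_t(\lambda)=\frac{t\lambda\dot\tau_t}{(1+\lambda\tau_t)^2} .
\]

Step 2. (Scalar estimates.) Fix $\lambda$ and put $y=\lambda t^3$. Where $\tau_t=1$ we have $\omega_t=0$. Elsewhere $\lambda\tau_t=y\wedge y^{2/3}$, and \eqref{eq:tau} gives
\[
\omega_t\le3\min\{\lambda\tau_t,(\lambda\tau_t)^{-1}\}=3(y\wedge y^{-2/3}).
\]
Consequently,
\begin{equation}\label{eq:scalar}
\lambda t^3\omega_t^2\le9(y^3\wedge y^{-1/3}),\qquad
\lambda t^6\omega_t^2\le\frac{9(y^4\wedge y^{2/3})}\lambda1\{\tau_t<1\}\le9\tau_t,\qquad
\lambda\omega_t\le\frac3{\tau_t}.
\end{equation}
We have $dt/t=dy/(3y)$, and $dt/t\le d\tau_t/(2\tau_t)$ where $\tau_t<1$. Hence
\begin{equation}\label{eq:integrals}
\int\lambda t^3\omega_t^2\frac{dt}t\le10,\qquad
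\int_{\{\tau_t\le1/m\}}\lambda t^6\omega_t^2\frac{dt}t\le\frac9{2m},\qquad
\int_{\{1/m<\tau_t<1\}}\frac1{\tau_t}\frac{dt}t\le\frac m2 .
\end{equation}
Write $w_t=w_t^-+w_t^+$, where $w_t^-$ is the component in the eigenspaces with $\tau_t(\lambda)\le1/m$. Let $u_\lambda$ be the projection of $u$ on the eigenspace of $\lambda$.

Step 3. (Directions observed with low precision.) Apply Lemma \ref{lem:pair} with $w=w_t^-$, and call the resulting function $f_t$. Its explicit form shows that it is jointly measurable, and that $E|f_t(\X,Z_t)|=O(t^3)$ as $t\to0$. By \eqref{eq:grad} and \eqref{eq:large}, the hypothesis of Lemma \ref{lem:entropy} holds with
\[
A_t^2=Cm(t^3+mt^6)|\Sigma^{1/2}w_t^-|^2=Cm\sum_\lambda|u_\lambda|^2(t^3+mt^6)\lambda\omega_t^2\,1\{\tau_t\le1/m\}.
\]
The first two bounds in \eqref{eq:integrals} give $\int A_t^2\,dt/t\le Cm$. Thus $|\int(w_t^-)'N_t\,dt/t|\le Cm$ outside an event of probability at most $2e^{-m}$.

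Step 4. (Directions observed with high precision.) Here we use the definition of $N_t$:
\[
(w_t^+)'N_t=(w_t^+)'M_t-E[(\Sigma w_t^+)'Z_t|\F_t].
\]
We have $w_t^+=0$ unless $t^3>1/m$, and $|\Sigma^{1/2}w_t^+|\le3t^{-3/2}$ by the first bound in \eqref{eq:scalar}. By Jensen's inequality, \eqref{eq:Smom}, and \eqref{eq:large},
\[
\Big\|\int(w_t^+)'M_t\frac{dt}t\Big\|_m\le C\sqrt m\int_{m^{-1/3}}^\infty t^{-3/2}\frac{dt}t\le Cm .
\]
For the other term, apply Lemma \ref{lem:entropy} to $f_t(\X,z)=(\Sigma w_t^+)'z$. If $r\le t$ and $\tau_t<1$, then $\tau_r\le(r/t)^2\tau_t$. The last bound in \eqref{eq:scalar} therefore gives $|T_r^{1/2}\Sigma w_t^+|\le(r/t)A_t$, with
\[
A_t^2=9\sum_\lambda|u_\lambda|^2\,\tau_t^{-1}1\{1/m<\tau_t<1\}.
\]
By \eqref{eq:integrals}, $\int A_t^2\,dt/t\le Cm$. This term is thus also at most $Cm$ outside an event of probability at most $2e^{-m}$. This proves \eqref{eq:goal}.

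Step 5. (Infinite dimension.) Let $P_k$ be the projection on the first $k$ vectors of an orthonormal basis, and let $G_k$ be the counterpart just constructed for $P_kS$. The laws of $G_k$ converge weakly to the centered Gaussian law with the covariance of $S$. So the pairs $(S,G_k)$ are tight, and their laws have a weak limit point. By Lemma 2.11 of \citet{DP}, this limit is the law of $(S,G)$ for some $G$ on an enlargement of the original space. The bound $E\exp(|\langle u,S-G\rangle|/Cb)\le2$ holds for unit vectors in the range of any $P_j$ by the portmanteau theorem. It extends to all unit vectors by Fatou's lemma. \qed

\subsection{Proof of Corollary \ref{cor:process}}
Let $q=\infty$. By Theorem \ref{thm:main}, the continuous process $a\mapsto\langle a,S-G\rangle$ is $C\Delta_\infty$-Lipschitz in the $\psi_1$ norm. Chaining \citep[Corollary 2.2.5]{VW} bounds its expected supremum over $\A$ by $C\Delta_\infty\Gamma(\A)$.

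For $q<\infty$, put $\Gamma=\Gamma(\A)$ and $b=\Delta_q\Gamma^{-2/q}$. Write $S=S_1+S_2$, where $S_1$ is the centered sum of the vectors $X_i1\{|X_i|\le b\}$. Couple $S_1$ with $G_1$ as above, with error at most $Cb\Gamma=C\Delta_q\Gamma^{1-2/q}$. Then choose $G_2$ so that $(G_1,G_2)$ is jointly Gaussian with the covariance of $(S_1,S_2)$. The vector $G=G_1+G_2$ is a Gaussian counterpart of $S$, and
\[
E|G_2|^2=E|S_2|^2\le\sum_iE|X_i|^21\{|X_i|>b\}\le\Delta_q^qb^{2-q}=(\Delta_q\Gamma^{1-2/q})^2 .
\]
The triangle inequality completes the proof. \qed

\section{Proofs for Section \ref{sec:cases}}

\subsection{Proof of Theorem \ref{thm:series}}
Apply Corollary \ref{cor:process} with $X_i=u_{i,n}/\sqrt n$ and $\A=a_n(\V)$. Here $\Delta_q\le\zeta_nn^{1/q-1/2}$. \qed

\subsection{Proof of Theorem \ref{thm:inference}}
We use two standard facts.

(a) Let $A_i$ be i.i.d.\ positive semidefinite $K\times K$ matrices with $\|A_i\|\le M$ and $\|EA_i\|\lesssim1$. Then $E\|\En A_i-EA_i\|\lesssim\sqrt{M\log(2K)/n}+M\log(2K)/n$. This is Rudelson's inequality; see \citet[Lemma 6.2]{BCCK}.

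(b) Let $G$ be centered Gaussian with $\|EGG'\|\le s^2$. By the Dudley and Borell inequalities, $\sup_{a\in\A}|a'G|$ has mean at most $Cs\sqrt{\Gamma(\A)}$, and it exceeds its mean by $sx$ with probability at most $e^{-x^2/2}$.

Put $\ell=\log n$ and $\rho=\zeta_nn^{1/q-1/2}$, so that \eqref{eq:growth} reads $\rho\ell^{3/2}\to0$. Since $K\lesssim\operatorname{tr}Q_n\le\zeta_n^2$, we have $\zeta_n\gtrsim1$ and $\log(2K)\lesssim\ell$. The eigenvalues of $\Omega_n$ are bounded above and away from zero.

Step 1. (Sample matrices.) By (a), $\|\widehat Q_n-Q_n\|=O_\P(\rho\sqrt\ell)$. We also have
\[
\|\En[\epsilon_i^2p_ip_i']-E[\epsilon_i^2p_ip_i']\|=O_\P(\rho\sqrt\ell).
\]
For $q=\infty$ this is again (a). For $q<\infty$, first truncate $\epsilon_i$ at $Mn^{1/q}$, where $M$ is a large constant. The truncation alters the sample with probability $O(M^{-q})$, and it alters the mean by $O(n^{2/q-1})=O(\rho^2)$ in operator norm.

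Step 2. (Strong approximation.) With $u_{i,n}=\Omega_n^{-1/2}Q_n^{-1}p_i\epsilon_i$, the expansion in Theorem \ref{thm:series} holds on $\mathcal S$ with
\[
R_n(v)=\frac{\bar\theta_n(v)-\theta_n(v)}{\sigma_n(v)}+a_n(v)'\sum_in^{-1/2}\Omega_n^{-1/2}(\widehat Q_n^{-1}-Q_n^{-1})p_i\epsilon_i .
\]
Given $V_1,\dots,V_n$, the summands in the last term are independent and centered. By Corollary \ref{cor:process} and (b), the conditional mean of the supremum of its absolute value is at most a constant times
\[
\|\widehat Q_n^{-1}-Q_n^{-1}\|\,\big(\rho\ell+\|\widehat Q_n\|^{1/2}\sqrt\ell\big)=O_\P(\rho\ell).
\]
Theorem \ref{thm:series} now gives Part 1. Since $\sigma_n\lesssim\zeta_n/\sqrt n$, Part 1 and (b) imply that $d_n:=\sup_{\mathcal S}|\widehat\theta_n-\theta_n|=O_\P(\rho\sqrt\ell)$.

Step 3. (Standard errors.) We have $|\widehat\epsilon_i^{\,2}-\epsilon_i^2|\le d_n(1+\epsilon_i^2)+d_n^2$. With Step 1, this gives $\|\widehat\Omega_n-\Omega_n\|=O_\P(\rho\sqrt\ell)$. Because the eigenvalues of $\Omega_n$ are bounded away from zero,
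\begin{equation}\label{eq:se}
\|\widehat\Omega_n^{1/2}-\Omega_n^{1/2}\|+\sup_\V|s_n/\sigma_n-1|=O_\P(\rho\sqrt\ell).
\end{equation}
Next,
\[
(\widehat a_n-a_n)'\N=\frac{\sigma_n}{s_n}\,a_n'\Omega_n^{-1/2}(\widehat\Omega_n^{1/2}-\Omega_n^{1/2})\N+\Big(\frac{\sigma_n}{s_n}-1\Big)a_n'\N .
\]
Apply (b) conditionally on the data, with $x=\sqrt{2\ell}$. Outside an event of conditional probability at most $2/n$, $\sup_\V|(\widehat a_n-a_n)'\N|$ is bounded by a function of the data that is $O_\P(\rho\ell)$.

Step 4. (Inference.) We use Theorem 2 of CLR, with a normalizing factor $\bar a_n\ge1$ that is the same for all subsets of $\V$. In our notation it states the following. Assume the continuity conditions in M(iii), and put $\bar\sigma_n=\sup_\V\sigma_n$. Suppose that, for some $\delta_n=o(1/\bar a_n)$ and $\delta_n'=o(\delta_n)$,
\begin{itemize}
\item $\sup_\V|t_n-a_n'\N_n|=o_\P(\delta_n)$;
\item $\P\{\sup_\V|(\widehat a_n-a_n)'\N|>\delta_n'\mid\text{data}\}=o_\P(1/\ell)$;
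\item $\P\{\sup_\V a_n'\N\ge\bar a_n+x/\bar a_n\}\le e^{-x/2}$ for all $x\ge0$;
\item $\bar a_n\bar\sigma_n\to0$ and $\sup_\V|s_n/\sigma_n-1|=o_\P(\delta_n/(\bar a_n+\log\ell))$.
\end{itemize}
Then $\P\{\theta_{n0}\le\widehat\theta_{n0}(p)\}\ge p-o(1)$ and $|\widehat\theta_{n0}(p)-\theta_{n0}|=O_\P(\bar a_n\bar\sigma_n)$.

Take $\bar a_n$ to be a multiple of $\sqrt\ell$ that is at least $2E\sup_\V|a_n'\N|$. The third condition then follows from (b), since $(\bar a_n/2+x/\bar a_n)^2\ge x$. By \eqref{eq:growth} and M(iv), we can choose $\delta_n=o(\ell^{-1/2})$ and $\delta_n'=o(\delta_n)$ with $\rho\ell=o(\delta_n')$ and $B_n=o_\P(\delta_n)$. The other three conditions follow from Part 1, Step 3, and \eqref{eq:se}. This proves Parts 2 and 3. \qed

\subsection{Proof of Theorem \ref{thm:kernel}}
Regard $L^2(|\widehat\K(\omega)|d\omega;\mathbb C^J)$ as a real Hilbert space by taking the real part of its inner product. Define
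\[
\phi_i(\omega)=U_ie^{\mathrm i\omega'Z_i/h},\qquad a_{z,j}(\omega)=e_j\,e^{\mathrm i\omega'z/h}\,\widehat\K(\omega)/|\widehat\K(\omega)| .
\]
By \eqref{eq:fourier}, $\langle a_{z,j},\phi_i\rangle=e_j'U_i\K((z-Z_i)/h)$. Moreover $|\phi_i|\lesssim|U_i|$, $|a_{z,j}|\lesssim1$, and
\[
|a_{z,j}-a_{\tilde z,j}|^2\le4(|z-\tilde z|/h)^\eta\int|\omega|^\eta|\widehat\K(\omega)|\,d\omega .
\]
After rescaling by a constant, the vectors $a_{z,j}$ thus form a subset $\A$ of the unit ball with $\Gamma(\A)\lesssim\log(1/h)$. Apply Corollary \ref{cor:process} to $X_i=(\phi_i-E\phi_i)/\sqrt n$, for which $\Delta_q\lesssim n^{1/q-1/2}$. The process $\mathbb B_n(g_v)=\langle a_{z,j},G\rangle/(h^{d/2}f_n(z))$ has the stated properties. \qed

\subsection{Proof of Corollary \ref{cor:edf}}
Constants here depend only on $d$. By the coordinatewise quantile transformation, we may assume that the marginals of $F$ are uniform on $(0,1]$. Let $L=\lceil\log_2n\rceil$, and consider all products of $d$ dyadic intervals $(k2^{-l},(k+1)2^{-l}]$ with $0\le l\le L$. Let $\phi(x)$ be the vector of their indicators at $x$, so that $|\phi(x)|^2=(L+1)^d$.

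If $z$ is on the grid of mesh $2^{-L}$, the box $(0,z]$ is a disjoint union of at most $(L+1)^d$ of these products. Thus $1\{x\le z\}=a_z'\phi(x)$ with $|a_z|^2\le(L+1)^d$. There are $(2^L+1)^d$ grid points. Corollary \ref{cor:process} with $q=\infty$ therefore gives a coupling on the grid with expected error $O(L^{d+1}/\sqrt n)$.

Extend the Gaussian vector on the grid to a continuous $F$-Brownian bridge $\mathbb B$, and round each $z$ down to the grid. Rounding changes $F$ by at most $d/n$. It changes $nF_n$ by at most $d$ times the largest number of observations in a slab $\{k2^{-L}<x_j\le(k+1)2^{-L}\}$. These $d2^L$ counts are binomial with mean at most one, so their maximum has mean $O(\log n)$. Finally, $E|\mathbb B(z)-\mathbb B(\tilde z)|^2\le\sum_j|z_j-\tilde z_j|$. By Dudley's inequality, the largest change in $\mathbb B$ has mean $O(\sqrt{\log n/n})$. \qed

\section{Proofs for Section \ref{sec:sharp}}

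\subsection{Proof of Theorem \ref{thm:sharp}}
Let $N=n/K$ be the expected number of observations in a cell.

Part 1. Put $\kappa=E\epsilon_i^3$, $x=\sqrt{c\log K}$, and $\alpha=(Ee^{x\epsilon_i/\sqrt N}-1)/K$. Since $x/\sqrt N\to0$,
\[
\log Ee^{xS_j}=n\log(1+\alpha)=\frac{x^2}2+\frac{(\kappa+o(1))x^3}{6\sqrt N},
\]
and the same expansion holds with $2x$ in place of $x$. For $j\ne k$ we have $Ee^{xS_j+xS_k}=(1+2\alpha)^n\le(1+\alpha)^{2n}$, so the variables $e^{xS_j}$ are negatively correlated. The variance of $\sum_je^{xS_j}$, divided by its squared mean, is therefore at most
\[
K^{-1}e^{(1+o(1))x^2}=K^{-1+c+o(1)} .
\]
This is $o(1/N)$, because $N\le Kn^{-2c}\le K^{1-2c}$. The same bound holds for $\sum_je^{x\N_{nj}}$, whose mean is $Ke^{x^2/2}$. By Chebyshev's inequality,
\[
x\max_j|S_j-\N_{nj}|\ge\log\sum_je^{xS_j}-\log\sum_je^{x\N_{nj}}=\frac{(\kappa+o_\P(1))x^3}{6\sqrt N}.
\]
Dividing by $x$ proves the claim.

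Part 2. Let $\epsilon_i$ be symmetric. Let $|\epsilon_i|=n^{1/q}$ with probability $1/n$, and otherwise let $|\epsilon_i|$ equal the constant that makes the variance one. That constant is at most one, so $E|\epsilon_i|^q\le2$. With probability at least $1-1/e$, some $|\epsilon_i|$ equals $n^{1/q}$. For at least one of the two signs of the first such $\epsilon_i$, its cell has $|S_j|\ge n^{1/q}/\sqrt N$. Thus $\max_j|S_j|\ge n^{1/q}/\sqrt N$ with probability at least $(1-1/e)/2$. By assumption this level is of larger order than $\sqrt{\log n}$, whereas $\max_j|\N_{nj}|=O_\P(\sqrt{\log n})$.

Part 3. Let $N_j$ be the number of observations in cell $j$, and let $\bar\epsilon_j$ be their mean. Since $N\sim\log^3n/c$, we have $\max_j|N_j/N-1|\to0$ in probability. With probability tending to one, both values of $\epsilon_i$ occur in every cell. On that event $\widehat\Omega_n$ is diagonal and invertible, so
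\[
k_{\widehat V_n}(p)\le k_\V(p)=x:=\Phi^{-1}(p^{1/K}).
\]
Here $K(1-\Phi(x))\to-\log p$ and $x^3/\sqrt N\to\sqrt{8c}$.

A standardized two-point variable satisfies $\epsilon_i^2=1+\kappa\epsilon_i$. Hence $s_n^2(j/K)=(1+\kappa\bar\epsilon_j-\bar\epsilon_j^2)/N_j$. Put $y_j=-\sqrt{N_j}\,\bar\epsilon_j$. When $y_j>0$,
\[
-\frac{\widehat\theta_n(j/K)}{s_n(j/K)}\ge y_j\Big(1+\frac{\kappa y_j}{2\sqrt{N_j}}\Big).
\]
Coverage of $\theta_{n0}=0$ therefore implies $y_j\le x_j$ for all $j$, where $x_j>0$ solves $x_j+\kappa x_j^2/(2\sqrt{N_j})=x$.

Given $V_1,\dots,V_n$, the $y_j$ are independent standardized sums of i.i.d.\ bounded variables with third moment $-\kappa$, and $x_j=O(N_j^{1/6})$. Cram\'er's theorem \citep[Chapter VIII]{Petrov} gives, uniformly in $j$,
\[
\P\{y_j>x_j\mid V_1,\dots,V_n\}\sim(1-\Phi(x_j))\exp\Big(-\frac{\kappa x_j^3}{6\sqrt{N_j}}\Big)\sim(1-\Phi(x))\exp\Big(\frac{\kappa\sqrt{8c}}3\Big).
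\]
The second relation uses $x(x-x_j)\to\kappa\sqrt{8c}/2$. The conditional probability that $y_j\le x_j$ for all $j$ thus converges in probability to $p^{\exp(\kappa\sqrt{8c}/3)}$. Taking expectations completes the proof. \qed

\end{document}
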